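# The oracle complexity of submodular minimization on lattices and semilattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a submodular function on a product of arbitrary finite lattices, given by a value oracle, can be minimized in strongly polynomial time. This answers a question of Cohen, Cooper, Jeavons and Krokhin. In contrast, minimizing a $k$-submodular function needs exponentially many queries for every $k\ge3$, which answers a question of Huber and Kolmogorov. We then determine exactly which modular semilattices admit efficient submodular minimization, answering a question that Hirai raised in his work on minimum 0-extensions. Kolmogorov's two classes of tree-submodular functions are also completely classified.

## 1. Introduction

The tractability of minimum 0-extension problems rests on generalized submodularity. Hirai and Mizutani [HM] show that an orbit-invariant directed metric on a modular lattice $L$ is submodular on $L\times L$. Hirai [H1] reduces the tractable undirected problems to submodular minimization on products of modular semilattices. Both proofs then use the linear programming theorem for valued CSPs [KTZ], which needs the objective to be an explicit sum of terms of bounded arity. For submodular set functions, a value oracle suffices [GLS, IFF, S]. We determine when it suffices in these more general settings.

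Throughout, $f:L_1\times\dots\times L_n\to\mathbb Q$ is given by a value oracle. The finite factors $L_i$ are given explicitly and have at least two elements, and $N=\sum_i|L_i|$. Operations on the product act coordinatewise. An algorithm is *strongly polynomial* if it uses $\operatorname{poly}(N)$ oracle calls, arithmetic operations and comparisons, on numbers whose size is polynomial in the size of the input and of the values of $f$.

### Previous results

A function on a lattice is *submodular* if $f(x)+f(y)\ge f(x\wedge y)+f(x\vee y)$. The question whether such functions on $L^n$ can be minimized in oracle-polynomial time for every finite lattice $L$ goes back to Cohen et al. [CCJK]; see also [KL, Ku, KTZ]. The following was known.

- Distributive lattices are tractable [GLS, S].
- Krokhin and Larose [KL] showed that homomorphic images, direct products and Mal'tsev products preserve tractability. This covers the pentagon.
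- Kuivinen [Ku] gave a pseudopolynomial algorithm for diamonds (the modular lattices of rank two). His thesis gives a good characterization for modular lattices.
- Fujishige, Király, Makino, Takazawa and Tanigawa [FKMTT] gave a polynomial algorithm for diamonds.

Beyond lattices, polynomial algorithms were known for bisubmodular [Q] and skew bisubmodular functions [FTY, HKr]. They were also known for strongly tree-submodular functions on binary trees, and for weakly tree-submodular functions on chains and forks [Kol].

The problem was left open for $k$-submodular functions [HKo], for other trees [Kol], and for modular semilattices [H1; H2, §3.1.4]. To our knowledge, no superpolynomial lower bound was known for any of these classes.

### New results

**Theorem 1.** *For arbitrary finite lattices $L_1,\dots,L_n$, a submodular function on $L_1\times\dots\times L_n$ can be minimized in strongly polynomial time.*

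The lattices are part of the input and need not be modular. The proof also gives a min–max theorem (Corollary 8).

On $\{0,1,\dots,k\}$, put $a\sqcap b=a\sqcup b=0$ if $a,b$ are distinct and nonzero. Otherwise let $\sqcap=\min$ and $\sqcup=\max$. A function is *$k$-submodular* if $f(x)+f(y)\ge f(x\sqcap y)+f(x\sqcup y)$.

**Theorem 2.** *Let $k\ge3$. Any randomized algorithm that decides, with success probability at least $2/3$, whether a $k$-submodular function $f:\{0,\dots,k\}^n\to\{-1,0,\dots,n\}$ has minimum $0$ or $-1$ needs at least*
$$\frac13\left(\frac{k}{2\sqrt{k-1}}\right)^{n}$$
*queries in the worst case.*

We next recall the setting of [H1]. Elements of a finite meet-semilattice are *bounded* if they have a common upper bound, and hence a join. The semilattice is *modular* if its principal ideals are modular lattices and any three pairwise bounded elements are bounded. A *valuation* is a strictly increasing rational function $v$ with $v(x)+v(y)=v(x\wedge y)+v(x\vee y)$ for all bounded $x,y$. It defines a metric and its intervals:
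$$d(x,y)=v(x)+v(y)-2v(x\wedge y),\qquad I(x,y)=\{u:d(x,u)+d(u,y)=d(x,y)\}.$$

For $\lambda\in[0,1]$, let $x\sqcup_\lambda y$ maximize $\lambda v(u\wedge x)+(1-\lambda)v(u\wedge y)$ over $u\in I(x,y)$. The maximizer is unique for all but finitely many $\lambda$. A function is *submodular* if
$$f(x)+f(y)\ge f(x\wedge y)+\int_0^1 f(x\sqcup_\lambda y)\,d\lambda. \tag{1}$$
This is the definition of [H1, §3], with the fractional join written as an integral. A product carries the sum of the valuations, so $\sqcup_\lambda$ acts coordinatewise.

Call $(L,v)$ **sticky** if there are $z\in L$ and a random element $Y\ge z$ such that
$$\mathbb E\,d(a,Y)>d(a,z)\qquad\text{for every }a\ge z. \tag{2}$$
This can be tested by one linear program for each $z$. The name is borrowed from sticky means on open books [Ho].

**Theorem 3.** *Submodular functions on a product of non-sticky valuated modular semilattices can be minimized in strongly polynomial time. If $L$ is sticky, then submodular minimization on $L^n$ needs $2^{\Omega(n)}$ queries, even with randomization.*

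Finally, order a rooted tree so that the root is least, and let $d$ be its unit-length metric. Kolmogorov [Kol] defines two pairs of operations.

- The *strong* pair returns the two middle vertices of the $x$–$y$ path, ancestor first. The two coincide if the path has even length.
- The *weak* pair returns $x\wedge y$ and the vertex of the path at distance $d(y,x\wedge y)$ from $x$.

The corresponding inequalities define *strongly* and *weakly tree-submodular* functions.

**Theorem 4.** *In each case below, minimization on $L^n$ takes oracle-polynomial time if the stated condition holds, and needs $2^{\Omega(n)}$ queries otherwise.*

1. *Submodular functions, where $L$ is a valuated modular semilattice in which every element is a join of atoms: the graph of unbounded pairs of atoms is bipartite.*
2. *Strongly tree-submodular functions on a rooted tree $L$: every vertex has at most two children.*
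3. *Weakly tree-submodular functions on a rooted tree $L$: there are at most two leaves (maximal elements).*

The algorithmic half of case 2 is Kolmogorov's theorem [Kol, Theorem 1].

The classical ellipsoid algorithm evaluates the convex closure of $f$ by Edmonds' greedy algorithm [E]. We ask for less. At each fractional point we find a linear minorant of $f$ whose value there is at least *some* value of $f$. Section 2 shows that this is enough, and Sections 3 and 5 construct such minorants. Section 4 proves the lower bounds.

## 2. Minimization from separable minorants

Let $\Delta\subseteq\mathbb R^N$ be the set of tuples $p=(p_1,\dots,p_n)$, where $p_i$ is a probability distribution on $L_i$. Its vertices are the incidence vectors $\chi_x$ of the points $x$ of the product.

A function $W$ is *separable* if $W(x)=\sum_i w_i(x_i)=w\cdot\chi_x$. We then write $W(p)=w\cdot p$. A **cut at $p$** is a pair $(W,z)$ such that
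$$W\text{ is separable},\qquad W(x)\le f(x)\ \text{ for all }x,\qquad W(p)\ge f(z).$$

**Lemma 5.** *Suppose that a cut at any rational $p\in\Delta$ can be computed with a number of oracle calls and arithmetic operations polynomial in $N$ and the size of $p$, on numbers of polynomial size. Then $f$ can be minimized in strongly polynomial time.*

*Proof.* We use two standard results.

- **Ellipsoid method** [GLS, Theorem 6.4.1]. Let $P\subseteq\mathbb R^N$ be a polyhedron definable by inequalities of size at most $\varphi$ each. Let it be given by a strong separation oracle whose answers have size polynomial in the query. In oracle time $\operatorname{poly}(N,\varphi)$, one can find a point of $P$ or conclude that $P$ is empty.
- **Rounding** [FT]. Given $w\in\mathbb Q^N$ and a positive integer $R$, one can find $\bar w\in\mathbb Z^N$ of size $\operatorname{poly}(N,\log R)$ with $\operatorname{sign}(\bar w\cdot b)=\operatorname{sign}(w\cdot b)$ for all integer $b$ satisfying $\|b\|_1<R$. This takes $\operatorname{poly}(N,\log R)$ arithmetic operations on numbers of polynomial size.

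Let $P=\operatorname{conv}\{\chi_x:x\text{ minimizes }f\}$. This is a 0/1 polytope, so we may take $\varphi=\operatorname{poly}(N)$. Run the ellipsoid algorithm and answer its queries $p$ as follows.

If $p\notin\Delta$, return a violated constraint of $\Delta$. Otherwise compute a cut $(W,z)$ and record $z$. Round $w$ with $R=2nQ+1$, where $Q$ is the least common denominator of $p$. Then $w\cdot(p-\chi_x)$ and $\bar w\cdot(p-\chi_x)$ have the same sign for every $x$. If $\bar w=0$, then $f(z)\le W(p)=W(x)\le f(x)$ for all $x$, and we stop with the minimizer $z$. Otherwise return $\bar w$ as a separating direction.

These answers are valid for the empty polyhedron. So, unless we stop early, the algorithm declares emptiness after $\operatorname{poly}(N)$ steps.

Suppose that no recorded $z$ is a minimizer. Then every cut and every minimizer $x$ satisfy
$$w\cdot(p-\chi_x)\ge f(z)-f(x)>0.$$
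Hence all answers are also valid for $P\ne\varnothing$, a contradiction. So the best recorded point is a minimizer. ∎

## 3. Arbitrary finite lattices

Write $\bot$ and $\top$ for the least and greatest elements. The main step concerns a single factor.

**Lemma 6 (slope lemma).** *Let $X$ be a random element of a finite lattice $L$, with distribution $p$. There are a chain $\bot=c_0<\dots<c_m=\top$ and slopes $1\ge\theta_1\ge\dots\ge\theta_m\ge0$ such that, for every $j$ and every submodular $g:L\to\mathbb R$,*
$$\mathbb E\big[g(X\wedge c_j)-g(X\wedge c_{j-1})\big]\ \ge\ \theta_j\big(g(c_j)-g(c_{j-1})\big). \tag{3}$$
*For rational $p$, such a chain and rational slopes can be computed in time polynomial in $|L|$ and the size of $p$.*

The chain need not be maximal. Consider the diamond with atoms $a,b,c$. For the uniform distribution on the atoms, one can take $\bot<\top$ with slope $1/2$. For the distribution $(3/5,1/5,1/5)$, one can take $\bot<a<\top$ with slopes $3/5$ and $2/5$.

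The proof finds a weighted chain that is unchanged when a small amount of $p$ is uncrossed into it and the total weight is rescaled. We then let that amount tend to zero. This resembles the vanishing-discount argument for invariant half-lines [Koh].

*Proof.* **Step 1: a fixed point.** For $b>0$, let $\mathcal C_b$ be the set of nonincreasing maps $h:\mathbb R\to L$ with $h(t)=\top$ for $t\le0$ and $h(t)=\bot$ for $t>b$. It is a complete lattice under the pointwise order. For $a\in L$ and $s\ge0$, define
$$(S_{a,s}h)(t)=h(t)\vee\big(a\wedge h(t-s)\big).$$
This operator preserves order and maps $\mathcal C_b$ into $\mathcal C_{b+s}$. Also,
$$h(t)\le(S_{a,s}h)(t)\le h(t-s). \tag{4}$$

For $\varepsilon>0$, let $\Phi_\varepsilon$ be the composition of the operators $S_{a,\varepsilon p(a)}$, $a\in L$, in a fixed order. The map sending $h$ to $t\mapsto(\Phi_\varepsilon h)((1+\varepsilon)t)$ is an order-preserving self-map of $\mathcal C_1$. By the Knaster–Tarski theorem it has a fixed point $h_\varepsilon$. Thus
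$$(\Phi_\varepsilon h_\varepsilon)(t)=h_\varepsilon\big(t/(1+\varepsilon)\big). \tag{5}$$

**Step 2: the chain.** For $a\ne\bot$, put $\tau_\varepsilon(a)=\sup\{t:h_\varepsilon(t)\ge a\}\in[0,1]$. Restrict to a sequence $\varepsilon\to0$ along which every $\tau_\varepsilon(a)$ converges, say to $\tau(a)$. Let $\theta_1>\dots>\theta_m$ be the distinct limits, and put $\theta_0=+\infty$ and $\theta_{m+1}=-\infty$.

Fix a compact subset of $(\theta_{j+1},\theta_j)$. For all small $\varepsilon$ and all $t$ in that subset,
$$\{a\ne\bot:a\le h_\varepsilon(t)\}=\{a\ne\bot:\tau(a)\ge\theta_j\}.$$
So $h_\varepsilon$ is eventually constant there, and its value $c_j$ depends only on $j$. The displayed sets grow strictly with $j$, from $\varnothing$ to $L\setminus\{\bot\}$. Hence $\bot=c_0<\dots<c_m=\top$.

**Step 3: the inequality.** Fix $j\in\{1,\dots,m\}$, a submodular $g$, and numbers $\alpha,\beta$ with
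$$\theta_{j+1}<\alpha<\theta_j<\beta<\theta_{j-1}.$$
For small $\varepsilon$, the map $h_\varepsilon$ equals $c_j$ on a fixed neighbourhood of $\alpha$, and equals $c_{j-1}$ on a fixed neighbourhood of $\beta$.

Let $h$ be any intermediate map in the computation of $\Phi_\varepsilon h_\varepsilon$. By (4), $h_\varepsilon(t)\le h(t)\le h_\varepsilon(t-\varepsilon)$. So, for small $\varepsilon$, we have $h=c_j$ on $[\alpha-\varepsilon,\alpha]$ and $h=c_{j-1}$ on $[\beta-\varepsilon,\beta]$.

The meet of $h(t)$ and $a\wedge h(t-s)$ is $a\wedge h(t)$. Submodularity therefore gives
$$g\big((S_{a,s}h)(t)\big)-g(h(t))\le g\big(a\wedge h(t-s)\big)-g\big(a\wedge h(t)\big).$$
For $s\le\varepsilon$, the integral of the right side over $[\alpha,\beta]$ is
$$\int_{\alpha-s}^{\alpha}g(a\wedge h(t))\,dt-\int_{\beta-s}^{\beta}g(a\wedge h(t))\,dt=s\big[g(a\wedge c_j)-g(a\wedge c_{j-1})\big].$$
Sum over the operators in $\Phi_\varepsilon$ and use (5). With $G=g\circ h_\varepsilon$, we obtain
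$$\int_\alpha^\beta\Big[G\Big(\frac t{1+\varepsilon}\Big)-G(t)\Big]dt\le\varepsilon\,\mathbb E\big[g(X\wedge c_j)-g(X\wedge c_{j-1})\big].$$
Since $G$ is constant near $\alpha$ and near $\beta$, for small $\varepsilon$ the left side equals
$$(1+\varepsilon)\int_{\alpha/(1+\varepsilon)}^{\beta/(1+\varepsilon)}G-\int_\alpha^\beta G=\varepsilon\Big[\int_\alpha^\beta G+\alpha g(c_j)-\beta g(c_{j-1})\Big].$$
So the left side of (3) is at least $\alpha g(c_j)-\beta g(c_{j-1})-(\beta-\alpha)\max|g|$. Letting $\alpha,\beta\to\theta_j$ proves (3).

**Step 4: computation.** For $c<c'$, let $J(c,c')$ be the set of $\theta\in[0,1]$ for which the step from $c$ to $c'$ satisfies (3) for all submodular $g$. Let $e_a$ denote the unit vectors of $\mathbb R^L$. By Farkas' lemma, the condition on $\theta$ is
$$\sum_a p(a)(e_{a\wedge c'}-e_{a\wedge c})-\theta(e_{c'}-e_c)\ \in\ \operatorname{cone}\{e_a+e_b-e_{a\wedge b}-e_{a\vee b}:a,b\in L\}.$$
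Thus $J(c,c')$ is a closed interval, possibly empty. Two linear programs of polynomial size determine it.

Set $\kappa(\bot)=1$. Proceeding upwards through $L$, define
$$\kappa(c')=\max\bigcup_{c<c'}\big\{\theta\in J(c,c'):\theta\le\kappa(c)\big\},$$
where $\max\varnothing=-\infty$. For the chain of Step 2, induction gives $\kappa(c_j)\ge\theta_j$ for $j\ge1$. Hence $\kappa(\top)\ge0$, and backtracking yields a valid chain with nonincreasing slopes. Each of these slopes is an endpoint of some $J(c,c')$, so it has polynomial size. ∎

Now let $f$ be submodular on the product. Call a chain $\bot=z_0<\dots<z_M=\top$ in the product *axial* if each step changes one coordinate. Suppose that step $\ell$ changes coordinate $i(\ell)$ from $a_\ell$ to $b_\ell$. Let $g_\ell(a)$ be the value of $f$ at $z_\ell$ with coordinate $i(\ell)$ replaced by $a$. Each $g_\ell$ is submodular on $L_{i(\ell)}$. The *greedy minorant* of the chain is the separable function
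$$W(x)=f(z_0)+\sum_{\ell=1}^M\Big[g_\ell(x_{i(\ell)}\wedge b_\ell)-g_\ell(x_{i(\ell)}\wedge a_\ell)\Big].$$

**Lemma 7.** $W\le f$.

*Proof.* Fix $x$ and $\ell$, and write $i=i(\ell)$. Let $y$ be $z_\ell$ with coordinate $i$ replaced by $x_i\wedge a_\ell$. The meet of $y$ and $x\wedge z_\ell$ is $x\wedge z_{\ell-1}$. Their join is $z_\ell$ with coordinate $i$ replaced by $x_i\wedge b_\ell$. Hence
$$f(x\wedge z_\ell)-f(x\wedge z_{\ell-1})\ge g_\ell(x_i\wedge b_\ell)-g_\ell(x_i\wedge a_\ell).$$
Summing over $\ell$ proves the lemma. ∎

**Proof of Theorem 1.** Given $p\in\Delta$, apply Lemma 6 to each $(L_i,p_i)$. Merge the steps of the $n$ chains in order of nonincreasing slope, keeping the order within each chain. This gives an axial chain with slopes $\theta^{(1)}\ge\dots\ge\theta^{(M)}$. Put $\theta^{(0)}=1$ and $\theta^{(M+1)}=0$.

Let $W$ be its greedy minorant. Applying (3) to each $g_\ell$ gives
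$$W(p)\ge f(z_0)+\sum_{\ell=1}^M\theta^{(\ell)}\big(f(z_\ell)-f(z_{\ell-1})\big)=\sum_{\ell=0}^M\big(\theta^{(\ell)}-\theta^{(\ell+1)}\big)f(z_\ell)\ge\min_\ell f(z_\ell).$$
So $W$ and the best $z_\ell$ form a cut at $p$. The chain is computed without consulting $f$, and $W$ takes $O(N^2)$ oracle calls. Lemma 5 completes the proof. ∎

**Corollary 8 (min–max theorem).** *For submodular $f$ on a product of finite lattices,*
$$\min f=\max_W\ \sum_{i=1}^n\min_{a\in L_i}w_i(a),$$
*where $W=\sum_i w_i$ ranges over convex combinations of at most $N+1$ greedy minorants.*

*Proof.* Lemma 7 gives "$\ge$". There are finitely many greedy minorants, and for every $p\in\Delta$ one of them satisfies $W(p)\ge\min f$. By the minimax theorem, a single convex combination satisfies this for all $p$. Carathéodory's theorem bounds the number of terms. ∎

In particular, the directed 0-extension problem on modular lattices treated in [HM] remains strongly polynomial when an arbitrary submodular oracle term is added to the objective.

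## 4. Exponential lower bounds

Let $L$ be a finite set with an operation $\sqcap$ and operations $\sqcup_\lambda$ that are piecewise constant in $\lambda\in[0,1]$. In this section, *submodular* means (1) with $\sqcap$ in place of $\wedge$. A pair $(\sqcap,\sqcup)$ is the case in which $\sqcup_\lambda$ does not depend on $\lambda$.

We use the standard method of hiding a random solution, applied to $k$-submodular *maximization* in [ITY]. The hard functions come from submodularity of the metric, the same property that underlies the tractability of 0-extension problems.

**Lemma 9.** *Let $d$ be a rational metric on $L$ that is submodular on $L^2$. Let $z\in L$, and let $Y$ be a random element of $L$ such that:*

1. *for each possible value $y$ of $Y$, the operations $\sqcap$ and almost every $\sqcup_\lambda$ act on $\{z,y\}$ as minimum and maximum, with $z$ least;*
2. *$\mathbb E\,d(a,Y)>d(a,z)$ for all $a\in L$.*

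*Then randomized submodular minimization on $L^n$ needs $2^{\Omega(n)}$ queries.*

*Proof.* Extend $d$ to $L^n$ by summing over coordinates, and put $\mathbf z=(z,\dots,z)$. Let $t\in L^n$ have independent coordinates distributed as $Y$. Define
$$f_0(x)=d(x,\mathbf z),\qquad f_t(x)=\min\{d(x,\mathbf z),\ d(x,t)-1\}.$$
Their minima are $0$ and $-1$, and $f_0$ is submodular because $d$ is.

To see that $f_t$ is submodular, write $f_t(x)=d(x,u)+r$ and $f_t(x')=d(x',u')+r'$, where $(u,r),(u',r')\in\{(\mathbf z,0),(t,-1)\}$. Then
$$d(x,u)+d(x',u')\ge d(x\sqcap x',u\sqcap u')+\int_0^1d(x\sqcup_\lambda x',u\sqcup_\lambda u')\,d\lambda.$$
By hypothesis 1, the pair $(u\sqcap u',u\sqcup_\lambda u')$ is $(u,u')$ or $(u',u)$, and it is the same for almost all $\lambda$. Adding $r+r'$ to both sides gives the submodular inequality for $f_t$.

For fixed $x$, we have $f_t(x)\ne f_0(x)$ exactly when
$$\sum_{i=1}^n\big(d(x_i,t_i)-d(x_i,z)\big)<1. \tag{6}$$
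The summands are independent and bounded. By hypothesis 2, their means are at least a positive constant. Let $\eta$ be the largest probability of (6) over all $x$. Hoeffding's inequality gives $\eta\le2^{-\Omega(n)}$.

Run a $q$-query algorithm on $f_0$ and on $f_t$ with the same random bits. The queries made on $f_0$ are independent of $t$. So the two runs differ with probability at most $q\eta$. Distinguishing the two minima with success probability $2/3$ therefore requires $q\ge1/(3\eta)$. An algorithm that finds a minimizer distinguishes them with one more query. ∎

The next fact is well known. We include its short proof.

**Lemma 10.** *The metric of a rooted tree is both strongly and weakly tree-submodular.*

*Proof.* The operations are commutative. By the triangle inequality, it suffices to show that moving $x$ across one edge, with $y$ fixed, moves the two outputs by total distance at most one.

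For the strong pair, the midpoint of the path moves by $1/2$. So exactly one output moves, across one edge.

For the weak pair, let $x'$ be a child of $x$. If $x'\le y$, the meet moves from $x$ to $x'$ and the second output stays at $y$. Otherwise the meet is unchanged, and the second output moves across one edge. ∎

**Proof of Theorem 2.** The $k$-submodular operations are the weak pair on the star with root $0$ and leaves $1,\dots,k$. Apply Lemmas 9 and 10 with $z=0$ and $Y$ uniform on the leaves.

A summand in (6) is $-1$ if $x_i=t_i$ and is $1$ otherwise. Its mean is at least $1-2/k>0$, so the hypotheses hold. With $U=|\{i:x_i=t_i\}|$, the hard functions are
$$f_0(x)=|\operatorname{supp}x|,\qquad f_t(x)=|\operatorname{supp}x|-\max\{0,\ 2U-n+1\}.$$
They differ exactly when $U\ge n/2$. By Markov's inequality,
$$\Pr[U\ge n/2]\le\frac{\mathbb E\,(k-1)^U}{(k-1)^{n/2}}\le\frac{(2(k-1)/k)^n}{(k-1)^{n/2}}=\left(\frac{2\sqrt{k-1}}k\right)^n.$$
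The bound $q\ge1/(3\eta)$ proves the theorem. ∎

## 5. The dichotomy for modular semilattices

### 5.1 Gates and joins

Let $(L,v)$ be a valuated modular semilattice. We first recall some standard geometry (see [H1]), with proofs. We have
$$\tfrac12\big(d(x,u)+d(u,y)-d(x,y)\big)=\big[v(u)-v((u\wedge x)\vee(u\wedge y))\big]+\big[v(x\wedge y)-v(x\wedge y\wedge u)\big].$$
Both brackets are nonnegative. Hence
$$u\in I(x,y)\iff u\ge x\wedge y\ \text{ and }\ u=a\vee b\text{ for some }a\le x,\ b\le y. \tag{7}$$

Fix $c$ and $x$. Since pairwise bounded triples are bounded, the elements below $x$ that are bounded with $c$ are closed under joins. Let $x^c$ be the largest of them, and put
$$\gamma_c x=x^c\vee c,\qquad\delta_c(x)=d(x,\gamma_c x).$$
If $y\ge c$, then $x\wedge y\le x^c$. So (7) gives
$$d(x,y)=\delta_c(x)+d(\gamma_c x,y)\qquad(y\ge c). \tag{8}$$
Thus $\gamma_c x$, the *gate* of $x$, is the unique element above $c$ nearest to $x$. Minimizing (8) over $y\ge c'$ gives
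$$\gamma_{c'}\gamma_c x=\gamma_{c'}x,\qquad\delta_{c'}(x)=\delta_c(x)+\delta_{c'}(\gamma_c x)\qquad(c\le c'). \tag{9}$$

We use only three properties of the operations $\sqcup_\lambda$.

- **(J1)** $x\sqcup_\lambda y\in I(x,\gamma_y x)$ for almost every $\lambda$.
- **(J2)** $\int_0^1d(x,x\sqcup_\lambda y)\,d\lambda=v(y)-v(x\wedge y)$.
- **(J3)** The metric $d$ is submodular on $L\times L$.

Property (J3) is a theorem of Hirai [H1, §3].

*Proof of (J1).* Let $0<\lambda<1$ and $u=x\sqcup_\lambda y$. Put $a=u\wedge x$ and $b=u\wedge y$, so $u=a\vee b$. The elements $a,b,x^y$ are pairwise bounded. Hence $u\vee x^y$ exists, and it lies in $I(x,y)$ by (7). Optimality of $u$ forces $x^y\le a$. Thus $u\ge x^y=x\wedge\gamma_y x$. Since $a\le x$ and $b\le\gamma_y x$, (7) gives (J1). ∎

*Proof of (J2).* Write $u_\lambda=x\sqcup_\lambda y$, and let $H(\lambda)$ be the maximum value in its definition. Then $H$ is continuous and piecewise linear, with $H(0)=v(y)$ and $H(1)=v(x)$. Almost everywhere, $H'(\lambda)=v(u_\lambda\wedge x)-v(u_\lambda\wedge y)$. By (7), $v(u_\lambda)=v(u_\lambda\wedge x)+v(u_\lambda\wedge y)-v(x\wedge y)$. Therefore
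$$d(x,u_\lambda)=v(x)-v(x\wedge y)-H'(\lambda).$$
Integration gives (J2). ∎

A rooted tree is a modular semilattice, with depth as its valuation. Its weak pair also has these three properties. For (J1), note that $\gamma_y x=x$ if $x\ge y$, and $\gamma_y x=y$ otherwise. Property (J2) is the definition of the weak pair, and (J3) is Lemma 10. **So the proof of Theorem 3 below also applies to weakly tree-submodular functions.**

### 5.2 The sticky case

Take $z$ and $Y$ as in (2). By (J1) and (J2), the operations act on comparable pairs as minimum and maximum. By (8), for every $a\in L$,
$$d(a,Y)-d(a,z)=d(\gamma_z a,Y)-d(\gamma_z a,z).$$
So the inequality in (2) holds for all $a\in L$. Lemma 9 and (J3) give the lower bound.

### 5.3 The non-sticky case

On a product, gates act coordinatewise and each $\delta_c$ is separable. Properties (J1) and (J2) pass to products.

**Lemma 11.** *Let $f$ be submodular, let $z<z'$, and let $s\in\mathbb R$ satisfy*
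$$f(z')-f(e)\le s\,\big(v(z')-v(e)\big)\qquad\text{for all }e\in[z,z'].$$
*Then $f(\gamma_{z'}y)-f(y)\le s\,\delta_{z'}(y)$ for every $y\ge z$.*

*Proof.* Put $F=f+s\delta_{z'}$ and $\gamma=\gamma_{z'}y$. We prove $F(y)\ge f(\gamma)$ by induction on $\delta_{z'}(y)$, which takes finitely many values. The case $y\ge z'$ is trivial.

Otherwise let $u_\lambda=y\sqcup_\lambda z'$. By (J1), $u_\lambda\in I(y,\gamma)$ for almost every $\lambda$. Hence $u_\lambda\ge y\wedge\gamma\ge z$. By the triangle inequality, $\gamma$ is also the element above $z'$ nearest to $u_\lambda$, and
$$\delta_{z'}(u_\lambda)=\delta_{z'}(y)-d(y,u_\lambda).$$
Apply submodularity to $y,z'$, then the hypothesis with $e=y\wedge z'$, and then (J2):
$$f(y)\ge\int_0^1f(u_\lambda)\,d\lambda-s\big(v(z')-v(y\wedge z')\big)=\int_0^1\big[f(u_\lambda)-s\,d(y,u_\lambda)\big]d\lambda.$$
Thus $F(y)\ge\int_0^1F(u_\lambda)\,d\lambda$.

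By (J2), $u_\lambda\ne y$ on a set of positive measure. On that set, induction gives $F(u_\lambda)\ge f(\gamma)$. Off that set, $F(u_\lambda)=F(y)$. It follows that $F(y)\ge f(\gamma)$. ∎

Suppose that no $L_i$ is sticky, and let $p\in\Delta$. We construct a cut at $p$ by two rounds of minimum-ratio choices, in the manner of Harder–Narasimhan filtrations.

**Step 1: a chain determined by $p$.** In the factor $L_i$, let $X$ have distribution $p_i$, and put $\sigma_i(c)=\mathbb E\,\delta_c(X)$. Start with $c_0=\bot$. While $c_{j-1}$ is not maximal, choose $c_j>c_{j-1}$ to minimize
$$\rho_j=\frac{\sigma_i(c_j)-\sigma_i(c_{j-1})}{v(c_j)-v(c_{j-1})}.$$
By (9), $\rho_j\ge0$. The ratio from $c_{j-1}$ to $c_{j+1}$ is a weighted mean of $\rho_j$ and $\rho_{j+1}$, and it is at least $\rho_j$. Hence $\rho_j\le\rho_{j+1}$.

We claim that $\rho_j\le1$. Put $c=c_{j-1}$ and $Y=\gamma_cX$. Since $L_i$ is not sticky, some $a\ge c$ satisfies $\mathbb E\,d(a,Y)\le d(a,c)$. If $a=c$, then $Y=c$ almost surely, and every $a>c$ satisfies this inequality too. So we may take $a>c$. By (9),
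$$\sigma_i(a)-\sigma_i(c)=\mathbb E\,\delta_a(Y)\le\mathbb E\,d(a,Y)\le v(a)-v(c),$$
which proves the claim.

Merge the steps of all factors in order of nondecreasing ratio, keeping the order within each factor. This gives a chain $\bot=z_0<\dots<z_M$ in the product. Each step changes one coordinate, and $z_M$ is maximal. Denote the ratios by $\rho^{(1)}\le\dots\le\rho^{(M)}$, and put $\rho^{(0)}=0$ and $\rho^{(M+1)}=1$.

**Step 2: a refinement determined by $f$.** Fix a step $\ell$. The interval $[z_{\ell-1},z_\ell]$ has at most $N$ elements, and we query $f$ on all of them. Build a chain $z_{\ell-1}=e_0<\dots<e_m=z_\ell$ by choosing $e_r\in(e_{r-1},z_\ell]$ to minimize
$$s_r=\frac{f(e_r)-f(e_{r-1})}{v(e_r)-v(e_{r-1})}.$$
As before, $s_1\le\dots\le s_m$. Define the separable function
$$U_\ell(x)=\sum_{r=1}^m s_r\big(\delta_{e_r}(x)-\delta_{e_{r-1}}(x)\big).$$

By minimality, each triple $(e_{r-1},e_r,s_r)$ satisfies the hypothesis of Lemma 11. Apply that lemma to $y=\gamma_{e_{r-1}}x$, use (9), and sum over $r$:
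$$f(\gamma_{z_\ell}x)-f(\gamma_{z_{\ell-1}}x)\le U_\ell(x).$$
We have $\gamma_{z_0}x=x$. Since $z_M$ is maximal, $\gamma_{z_M}x=z_M$. Summing over $\ell$ shows that
$$W=f(z_M)-\sum_{\ell=1}^M U_\ell$$
is a separable minorant of $f$.

**Step 3: its value at $p$.** For $x$ in the product, write $\sigma(x)=\sum_i\sigma_i(x_i)$. For the refinement of step $\ell$, put
$$\phi_r=\sigma(e_r)-\sigma(e_0)-\rho^{(\ell)}\big(v(e_r)-v(e_0)\big).$$
The choice in Step 1 gives $\phi_r\ge0$ and $\phi_0=\phi_m=0$. Summation by parts yields
$$\begin{aligned}
U_\ell(p)&=\sum_{r=1}^m s_r\big(\sigma(e_r)-\sigma(e_{r-1})\big)\\
&=\rho^{(\ell)}\big(f(z_\ell)-f(z_{\ell-1})\big)+\sum_{r=1}^{m-1}(s_r-s_{r+1})\phi_r\\
&\le\rho^{(\ell)}\big(f(z_\ell)-f(z_{\ell-1})\big).
\end{aligned}$$
Consequently,
$$W(p)\ge\sum_{\ell=0}^M\big(\rho^{(\ell+1)}-\rho^{(\ell)}\big)f(z_\ell)\ge\min_\ell f(z_\ell).$$
We have found a cut at $p$ with $\operatorname{poly}(N)$ oracle calls and arithmetic operations, on numbers of polynomial size. Lemma 5 completes the proof of Theorem 3. ∎

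## 6. Proof of Theorem 4

**Case 2.** Binary trees are tractable by [Kol, Theorem 1]. If $z$ has at least three children, let $Y$ be uniform on three of them. For any vertex $a$, at least two of these children are at distance $d(a,z)+1$ from $a$. The third is at distance at least $d(a,z)-1$. So Lemmas 9 and 10 give the lower bound.

For cases 1 and 3, Section 5 reduces the task to deciding stickiness. Write $v_z=v-v(z)$. Condition (2) is equivalent to
$$\mathbb E\,v_z(a\wedge Y)<\tfrac12\,\mathbb E\,v_z(Y)\qquad\text{for every }a\ge z. \tag{10}$$

Suppose that there are $A,B\in L$ such that
$$y=(y\wedge A)\vee(y\wedge B)\qquad\text{for all }y\in L. \tag{11}$$
Then $L$ is not sticky. Indeed, for $y\ge z$ we have $y\wedge A\le\gamma_zA$ and $y\wedge B\le\gamma_zB$. Hence $y=(y\wedge\gamma_zA)\vee(y\wedge\gamma_zB)$, and
$$v_z(y)\le v_z(y\wedge\gamma_zA)+v_z(y\wedge\gamma_zB).$$
So (10) fails for $a=\gamma_zA$ or for $a=\gamma_zB$.

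**Case 1.** Suppose that the graph is bipartite. Each colour class is pairwise bounded, so it has a join, by induction from the condition on triples. These two joins satisfy (11).

Otherwise take an odd cycle of atoms $a_1,\dots,a_{2r+1}$. Let $z=\bot$, and let $Y=a_j$ with probability proportional to $1/v_z(a_j)$. The atoms below any element $a$ form an independent set, so at most $r$ of them lie on the cycle. Hence $\mathbb E\,v_z(a\wedge Y)\le\frac r{2r+1}\mathbb E\,v_z(Y)$, and (10) holds.

**Case 3.** If there are at most two leaves, take them as $A,B$ in (11), with $A=B$ if there is only one. If some vertex has at least three children, the choice of $Y$ in case 2 shows that the tree is sticky.

It remains to consider a binary tree with at least three leaves. It has a vertex $z$ with children $w,w'$, and a vertex $b\ge w'$ with children $u,u'$. Put $h=d(z,b)$. Let $Y$ take the values $w,u,u'$ with weights $2h+1,1,1$. Before normalization, the weighted sum of $v_z(Y)$ is $4h+3$. For every $a\ge z$, the weighted sum of $v_z(a\wedge Y)$ is at most $2h+1$. So (10) holds. ∎

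Two questions remain open. Our algorithms use the ellipsoid method, and we do not know a combinatorial replacement. We also do not classify oracle complexity for arbitrary fractional polymorphisms. By Theorem 2, such a classification must differ from the one for finite-valued CSPs.
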